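\documentclass[a4paper, 11pt, leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{step}{Step}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\renewcommand{\SS}{\mathbb{S}}
\renewcommand{\H}{\mathscr{H}}
\renewcommand{\S}{\mathbf{S}}
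\newcommand{\eps}{\varepsilon}

\title{Topological singular sets of least mass: \\
sharp curvature estimates in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
 The topological singular sets selected by the Ginzburg-Landau energy are
 mass-minimising integral currents of codimension two. We prove an a priori
 curvature estimate for all such currents in~$\R^d$. On a compact subset of the
 domain, the part of the current where the second fundamental form
 exceeds~$\lambda$ has mass at most~$C\lambda^{-2}\log\lambda$, and~$C$ depends on
 the current only through its total mass. Branch points and higher multiplicity
 are allowed. The estimate is sharp, logarithm included, and it gives uniform
 $L^p$-bounds on the curvature for every~$p<2$. We deduce it from a bound on the
 oscillation of the tangent plane, obtained by comparing a minimiser with its own
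 translates. The same bound leads to a short proof of Almgren's regularity theorem
 for Euclidean currents of codimension two.
\end{abstract}

\section{Introduction}

Let~$\Omega\subseteq\R^d$ be an open set, with~$d\geq 4$, and let~$n := d-2$.
The topological singularities of a map~$\Omega\to\SS^1$ are described by its
distributional Jacobian, which is an $n$-dimensional flat chain with integer
coefficients. Every integral boundary of dimension~$n$ arises in this
way~\cite{ABO1}, so nothing special can be said about the geometry of a general
topological singular set. The ones produced by variational problems, however,
have least mass.

The goal of this paper is to show that, for these chains, \emph{the mass controls
the curvature}. Our main technical result, Theorem~\ref{th:main} in
Section~\ref{subsect:statement}, is a sharp bound on the mean oscillation of the
tangent plane at each scale. It implies a sharp weak-type estimate for the second
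fundamental form, Theorem~\ref{th:curvature}. The starting point is the idea behind the
operator~$\S$ of Canevari and Orlandi~\cite{CO1}: a vector-valued map carries a
whole family of singular sets, whose average mass is given by the coarea
formula. Here we use such a family as a supply of competitors.

The paper is organised as follows. Sections~\ref{subsect:background}
and~\ref{subsect:sketch} contain some background and an outline of the argument,
and the geometric results are stated in Section~\ref{subsect:applications}.
Section~\ref{sect:prelim} collects the classical facts we need.
Theorem~\ref{th:main} is proved in Section~\ref{sect:main}, and its consequences
are proved in Section~\ref{sect:appl}.

\subsection{Background and motivation}
\label{subsect:background}

Consider minimisers~$u_\eps\colon\Omega\to\R^2$ of the Ginzburg-Landau functional
\[
 E_\eps(u) := \int_\Omega \left\{\frac12|\nabla u|^2
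 + \frac{1}{4\eps^2}(1-|u|^2)^2\right\}
\]
under suitable Dirichlet conditions. As~$\eps\to0$, their Jacobians concentrate on
an $n$-dimensional integral current~$T$ that minimises
mass~\cite{LinRiviere, ABO2}. Canevari and Orlandi~\cite{CO1, CO2} extended this
picture to a large class of vacuum manifolds. They replaced the Jacobian by a family
of flat chains~$\S_c(u)$, indexed by the points~$c$ of the target space and built with
the projection method of Hardt, Kinderlehrer and Lin~\cite{HKL}. These results
identify the limiting defect set as a solution of Plateau's problem. It remains to
understand how much such a solution can bend.

For minimising \emph{hypersurfaces} this is well understood. The stability
inequality bounds the $L^2$-norm of the second fundamental form~$A$ by the mass, and
it is the basis of the theories of Schoen, Simon and Yau~\cite{SSY} and of Schoen and
Simon~\cite{SchoenSimon}. Cheeger and Naber~\cite{CheegerNaber} proved
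$L^p$-bounds for~$p<7$, and Naber and Valtorta~\cite{NaberValtorta} obtained the
optimal bound in weak~$L^7$.

In codimension two a minimiser may be very close to a plane with multiplicity,
and still contain any number of branch points and small necks. Flatness at one scale
then says little about smaller scales, and the methods above do not apply.
Almgren's theorem~\cite{Almgren}, revisited by De~Lellis and Spadaro~\cite{DLS}, states
that the singular set has dimension at most~$n-2$, in any codimension. The singular set
is discrete when~$n=2$~\cite{Chang}, and it is now known to be countably
$(n-2)$-rectifiable, by work of De~Lellis, Minter and Skorobogatova~\cite{DMS} and of
Krummel and Wickramasekera~\cite{KW}. These theorems analyse one current near
one point, and do not provide curvature bounds that persist when sheets collapse. Menne's
theorem~\cite{Menne} gives a second fundamental form almost everywhere on any
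stationary integral varifold, but not its integrability. To the best of our
knowledge, no bound for~$\int|A|$ in terms of the mass was known for minimisers of
codimension two, and for~$n\geq3$ it was not known that this integral is locally finite.

\subsection{Sketch of the construction}
\label{subsect:sketch}

Let~$T_1$, $T_2$ be minimisers, with mass measures~$\mu_1$, $\mu_2$. Their difference is
the topological singular set of a map~$v\colon\Omega\to\SS^1$. Given a compactly
supported function~$\psi$, consider the planar map~$e^\psi v$ and the chains
$T_1-\S_c(e^\psi v)$, for~$c\in\CC\setminus\{0\}$. Each of them agrees with~$T_2$
where~$\psi>\log|c|$ and with~$T_1$ where~$\psi<\log|c|$. It is therefore a competitor
for~$T_1$ if~$|c|>1$, and for~$T_2$ if~$|c|<1$. Integration in~$c$ gives
\[
 2\pi\int\psi\,\d(\mu_1-\mu_2)\leq\int|\nabla\psi|\,|\nabla v|.
\]
We take~$v$ harmonic, and we let~$\psi$ be the Newtonian potential of~$\mu_1-\mu_2$.
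If we ignore the cut-off, the result is formally
\begin{equation} \label{formal}
 \|\mu_1-\mu_2\|^2_{H^{-1}} - \|T_1-T_2\|^2_{H^{-1}}\leq 0.
\end{equation}
Both norms are infinite, but their divergent parts cancel. Now let~$T_2=T$, with mass
measure~$\mu$ and orientation~$\tau$, and let~$T_1$ run over the translates of~$T$ by
vectors of length at most~$\eps$. The average of the left-hand side of~\eqref{formal} is
a positive multiple of
\[
 \iint(\Gamma-\bar\Gamma)(x-x')\,|\tau(x)-\tau(x')|^2\,\d\mu(x)\,\d\mu(x'),
\]
where~$\Gamma$ is the Newtonian kernel and~$\bar\Gamma$ is its average on balls of
radius~$\eps$. The integrand is non-negative, because~$\Gamma$ is superharmonic.
Thus, the oscillation of~$\tau$ at scale~$\eps$ is controlled by the cost of the cut-off,
which is of order~$\eps^2\log(1/\eps)$.

Several ingredients have a history. Level sets of sphere-valued maps were used as
fillings by Almgren, Browder and Lieb~\cite{ABL}, and Newtonian potentials of Jacobians are
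a standard tool in Ginzburg-Landau theory~\cite{BBO}. For a complex
hypersurface~$\{P=0\}$ the potential of the mass is~$-\log|P|$, up to a harmonic
function~\cite{Lelong}, and our competitors are modelled on the pencil spanned by~$P$ and
a translate of~$P$. Micallef~\cite{Micallef} exploited the complex structure of the normal
bundle to study stable surfaces in~$\R^4$, and comparison with translates yields a priori
bounds for non-local minimal hypersurfaces~\cite{CSV}. In the proof of
Theorem~\ref{th:curvature} we also use elementary forms of two ideas
from~\cite{Almgren, DLS}: an almost flat minimiser splits into thin layers, and the
average of the sheets in a layer is almost harmonic.

\subsection{Applications}
\label{subsect:applications}

We say that~$T$ is \emph{minimising in~$\Omega$} if~$T$ is an $n$-dimensional,
integer-multiplicity rectifiable current in~$\Omega$, with finite mass and no boundary
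in~$\Omega$, and if $\M(T)\leq\M(T+\partial R)$ for any integral $(n+1)$-current~$R$ with
compact support in~$\Omega$. We write~$\mu$ for the mass measure of~$T$. The regular
set~$\Reg T$ consists of the points of~$\spt T$ near which~$\spt T$ is a smooth embedded
submanifold, and $\Sing T := \spt T\setminus\Reg T$. The second fundamental form
of~$\Reg T$ is denoted~$A$.

\begin{theorem} \label{th:curvature}
 Let~$K\subseteq\Omega$ be compact and let~$\Lambda>0$. There exists a constant
 $C=C(d, \Omega, K, \Lambda)$ such that, if~$T$ is minimising in~$\Omega$
 and~$\M(T)\leq\Lambda$, then
 \[
  \mu\big(\{x\in K\cap\Reg T\colon |A(x)|>\lambda\}\big)\leq C\,\frac{\log\lambda}{\lambda^2}
  \qquad\textrm{for any }\lambda\geq2.
 \]
\end{theorem}

\begin{corollary} \label{cor:Lp}
 Under the same assumptions, for any~$p\in[1,2)$ we have
 \[
  \int_{K\cap\Reg T}|A|^p\,\d\mu\leq C(d,\Omega,K,\Lambda,p).
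 \]
 Moreover, the varifold associated with~$T$ is a curvature varifold in the whole
 of~$\Omega$, in the sense of Hutchinson~\cite{Hutchinson}.
\end{corollary}

Neither the exponent nor the logarithm can be improved.

\begin{prop} \label{prop:sharp}
 For any~$d\geq4$ there exist~$c>0$, numbers~$\lambda_N\to+\infty$ and smooth
 minimising currents~$T_N$ in~$B_2$, with uniformly bounded mass, such that
 \[
  \mu_N\big(\{x\in B_1\colon|A_N(x)|>\lambda_N\}\big)\geq c\,\lambda_N^{-2}\log\lambda_N.
 \]
 In particular, the mass does not control~$A$ in~$L^2$, nor in weak~$L^2$.
\end{prop}

The proof of Theorem~\ref{th:curvature} does not rely on Almgren's theorem. In fact,
Theorem~\ref{th:main} is strong enough to imply it.

\begin{theorem}[Almgren~\cite{Almgren}, in codimension two] \label{th:Almgren}
 If~$T$ is minimising in~$\Omega$, then $\Sing T$ has Hausdorff dimension at most~$n-2$.
\end{theorem}

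Only the proof of this last statement is new. It uses no multiple-valued functions,
frequency function or centre manifold.

\subsection{Concluding remarks}

Our argument has two restrictions. It uses translations, so it is confined to the
Euclidean metric. It also uses the correspondence between $1$-forms with integer
periods and circle-valued maps, so it needs codimension two and integer
coefficients. We make no claim about higher codimension, or about the other coefficient
groups in~\cite{CO1}.

Proposition~\ref{prop:sharp} only concerns bounds that are uniform in~$T$. It
is possible that each single minimiser has~$A\in L^2_{\mathrm{loc}}$, and a singular set of
locally finite $\H^{n-2}$-measure. We have not been able to prove either statement.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Notation and preliminaries}
\label{sect:prelim}

We write~$B_r(x)$ for open balls in~$\R^d$, $B_r := B_r(0)$, and~$B^n_r$ for balls in~$\R^n$
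centred at the origin. The volume of~$B^n_1$ is~$\omega_n$. The letters~$C$, $c$ denote
positive constants that depend only on~$d$, $\Omega$, $K$ and~$\Lambda$.

\subsection{Minimising currents}
\label{subsect:currents}

We refer to~\cite{Simon} for the material in this section. Let~$T$ be minimising
in~$\Omega$. We denote by~$\tau$ its unit orienting $n$-vector, by~$P$ the orthogonal
projection onto its tangent plane, and by~$\nabla^T:=P\nabla$ the tangential gradient.
The Hodge dual $J:=(\star\tau)\mu$ is a measure with values in $2$-forms. It
satisfies~$|J|=\mu$, and~$\d J=0$ in~$\Omega$ because~$T$ has no boundary.

The current~$T$ is stationary, that is,
\begin{equation} \label{stationary}
 \int\nabla^T\varphi\,\d\mu=0\qquad\textrm{for any }\varphi\in C^1_{\mathrm c}(\Omega).
\end{equation}
Hence~\cite[Sections~17--18]{Simon}, if~$v\geq0$ is of class~$C^1$,
$\overline{B_r(x)}\subseteq\Omega$ and~$0<s<r$, then
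\begin{equation} \label{monotonicity}
 s^{-n}\int_{B_s(x)}v\,\d\mu\leq r^{-n}\int_{B_r(x)}v\,\d\mu
 +\int_s^r\rho^{-n}\int_{B_\rho(x)}|\nabla^Tv|\,\d\mu\,\d\rho.
\end{equation}
The density $\Theta(x):=\lim_{r\to0}\mu(B_r(x))/(\omega_nr^n)$ exists everywhere. It is at
least~$1$ on~$\spt T$, and it agrees $\mu$-a.e.\ with the multiplicity. For~$x$ in a compact
subset of~$\Omega$ and~$\overline{B_r(x)}\subseteq\Omega$, we obtain
\begin{equation} \label{density}
 \mu(B_r(x))\leq Cr^n,\qquad\textrm{and}\qquad
 \mu(B_r(x))\geq\omega_nr^n\quad\textrm{if }x\in\spt T.
\end{equation}

Two more results are needed, for Theorem~\ref{th:Almgren} only. First, a sequence of
minimising currents with bounded mass has a subsequence that converges to a minimising
current, and the mass measures converge as well~\cite[Section~34]{Simon}. Second, by
Allard's theorem~\cite{Allard} there exists~$\delta_0=\delta_0(d)\in(0,1)$ such
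that~$\Theta\geq1+\delta_0$ on~$\Sing T$.

\subsection{Circle-valued maps}

For~$v\in W^{1,1}(B,\SS^1)$, where~$B$ is a ball, let~$j(v):=v^1\d v^2-v^2\d v^1$.
Then~$|j(v)|=|\nabla v|$. The next statement is contained
in~\cite[Theorems~3.8 and~5.6]{ABO1}, together with the coarea formula.

\begin{prop} \label{prop:ABO}
 Let~$S$ be an integer-multiplicity rectifiable $n$-current of finite mass, without
 boundary in a neighbourhood of~$\overline B$, and let~$J_S$ be its Hodge dual.
 \begin{enumerate}[label=(\roman*)]
  \item There exists~$v\in W^{1,1}(B,\SS^1)$ such that~$\d j(v)=2\pi J_S$ in~$B$.
  \item For any such~$v$ and a.e.~$\vartheta\in(0,2\pi)$, the level
  set~$\{v=e^{i\vartheta}\}$ carries an integer-multiplicity rectifiable
  $(n+1)$-current~$R_\vartheta$ with~$\partial R_\vartheta=S$ in~$B$. For any Borel
  function~$g\geq0$,
  \[
   \int_0^{2\pi}\!\int_Bg\,\d\|R_\vartheta\|\,\d\vartheta=\int_Bg\,|\nabla v|.
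  \]
 \end{enumerate}
\end{prop}

\subsection{Potentials and differential forms}
\label{subsect:potentials}

Let~$\Gamma(z):=c_d|z|^{-n}$, normalised so that~$-\Delta\Gamma$ is~$2\pi$ times the Dirac
mass at the origin. We use two classical facts~\cite{Landkof}. A compact set of finite
$\H^{d-2}$-measure has zero Newtonian capacity. A non-empty compact set of zero capacity
carries a probability measure whose potential is~$+\infty$ at each point of the set (Evans'
theorem).

A $2$-form~$\omega$ is identified with an antisymmetric matrix, and
$|\omega|^2=\frac12\omega_{ij}\omega_{ij}$; repeated indices are summed. We have
$(\d^*\omega)_k=-\partial_i\omega_{ik}$ and
$(\d\omega)_{ijk}=\partial_i\omega_{jk}+\partial_j\omega_{ki}+\partial_k\omega_{ij}$.

\begin{lemma} \label{lemma:Gaffney}
 Let~$\chi\in C^\infty_{\mathrm c}(B_2)$. For any Lipschitz $2$-form~$\omega$,
 \[
  \int\chi^2|\d^*\omega|^2\leq\int\chi^2|\nabla\omega|^2+C(\chi)\int_{B_2}|\omega|^2.
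 \]
\end{lemma}
\begin{proof}
 We may assume that~$\omega$ is smooth. Direct computation gives
 \begin{gather*}
  |\d^*\omega|^2+|\d\omega|^2-|\nabla\omega|^2
  =\partial_i\omega_{ik}\,\partial_j\omega_{jk}-\partial_i\omega_{jk}\,\partial_j\omega_{ik},\\
  2\omega_{ik}\,\partial_i\omega_{jk}=\omega_{ik}(\d\omega)_{ijk}+\partial_j|\omega|^2.
 \end{gather*}
 We multiply the first identity by~$w:=\chi^2$, integrate by parts, and use the second:
 \[
  \begin{split}
   \int w\left(|\d^*\omega|^2+|\d\omega|^2-|\nabla\omega|^2\right)
   &=\int\partial_i\partial_jw\,\omega_{ik}\omega_{jk}
     +2\,\partial_jw\,\omega_{ik}\,\partial_i\omega_{jk}\\
   &=\int\partial_i\partial_jw\,\omega_{ik}\omega_{jk}-\Delta w\,|\omega|^2
     +\partial_jw\,\omega_{ik}(\d\omega)_{ijk}.
  \end{split}
 \]
 The last term in the integrand is at most $w|\d\omega|^2+C|\nabla\chi|^2|\omega|^2$.
\end{proof}

\section{The oscillation of the tangent plane}
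\label{sect:main}

\subsection{Statement of the main result}
\label{subsect:statement}

\begin{theorem} \label{th:main}
 Let~$K\subseteq\Omega$ be compact, and let~$T$ be minimising in~$\Omega$
 with~$\M(T)\leq\Lambda$. Then, for any~$\eps\in(0,1/2]$,
 \begin{equation} \label{main}
  \int_K\int_{B_\eps(x)}|\tau(x)-\tau(x')|^2\,\d\mu(x')\,\d\mu(x)
  \leq C\,\eps^{n+2}\log\frac1\eps.
 \end{equation}
\end{theorem}

For a smooth submanifold and small~$\eps$, the left-hand side is comparable
to~$\eps^{n+2}\int|A|^2$. In general it also measures the angles between different sheets
that come within distance~$\eps$ of each other. This second piece of information is
essential in Section~\ref{sect:appl}.

The estimate is trivial for~$\eps$ bounded away from zero. By covering and scaling, we
can therefore assume in the rest of this section that~$\Omega=B_5$,
that~$K=\overline{B}_1$, and that~$\spt T$ meets~$K$.

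\subsection{Comparison between two minimisers}

The following lemma is the only place where we use more than stationarity.

\begin{lemma} \label{lemma:comparison}
 Let~$T_1$, $T_2$ be minimising in a neighbourhood of a closed ball~$\overline B$, with
 mass measures~$\mu_1$, $\mu_2$ and Hodge duals~$J_1$, $J_2$. Let~$a\in L^1(B)$ be a
 $1$-form such that $\d a=2\pi(J_1-J_2)$ in~$B$. Then, for any Lipschitz function~$\psi$
 with compact support in~$B$,
 \[
  2\pi\int\psi\,\d(\mu_1-\mu_2)\leq\int|\nabla\psi|\,|a|.
 \]
\end{lemma}
\begin{proof}
 By mollification, we may assume that~$\psi$ is smooth. Let~$v_0$ be given by
 Proposition~\ref{prop:ABO}.(i), for~$S=T_1-T_2$. The form~$a-j(v_0)$ is closed, so it
 equals~$\d\phi$ for some~$\phi\in W^{1,1}(B)$. The map~$v:=e^{i\phi}v_0$
 satisfies~$j(v)=a$. Let~$R_\vartheta$ be its level sets.

 For a.e.~$\vartheta$ and a.e.~$t>0$, the current~$R_\vartheta\mres\{\psi>t\}$ is integral
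 and compactly supported in~$B$. By the definition of the slice
 $\langle R_\vartheta,\psi,t\rangle$, we have
 \[
  T_1-\partial\big(R_\vartheta\mres\{\psi>t\}\big)
  =T_1\mres\{\psi\leq t\}+T_2\mres\{\psi>t\}\pm\langle R_\vartheta,\psi,t\rangle.
 \]
 As~$T_1$ is minimising,
 \[
  \mu_1\{\psi>t\}-\mu_2\{\psi>t\}\leq\M(\langle R_\vartheta,\psi,t\rangle).
 \]
 For a.e.~$t<0$, the same argument for~$T_2$ gives
 \[
  \mu_2\{\psi<t\}-\mu_1\{\psi<t\}\leq\M(\langle R_\vartheta,\psi,t\rangle).
 \]
 Integrating in~$t$ and applying the slicing inequality, we obtain
 \[
  \int\psi\,\d(\mu_1-\mu_2)\leq\int|\nabla\psi|\,\d\|R_\vartheta\|.
 \]
 It remains to integrate in~$\vartheta$ and apply Proposition~\ref{prop:ABO}.(ii).
\end{proof}

\subsection{The potentials and their truncations}

By~\eqref{density}, the compact set~$\spt T\cap\partial B_4$ has finite $\H^n$-measure.
Let~$\nu$ be a measure on this set given by Evans' theorem, or~$\nu:=0$ if the set is
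empty. We define
\[
 \mu_*:=\mu\mres\overline B_4+\nu,\qquad J_*:=J\mres\overline B_4,\qquad
 f:=\Gamma*\mu_*,\qquad\Phi:=\Gamma*J_*.
\]
Then~$|J_*|\leq\mu_*$, $|\Phi|\leq f$ and~$\mu_*(\R^d)\leq C$. The lower bound
in~\eqref{density} and the choice of~$\nu$ imply that~$f=+\infty$ at each point
of~$\spt\mu_*$; this is the only purpose of~$\nu$. Being lower semicontinuous, and harmonic
away from~$\spt\mu_*$, the function~$f$ is continuous with values in~$(0,+\infty]$.
For~$y\in\R^d$, we write
\[
 D_yg:=g(\cdot+y)-g.
\]

\begin{lemma} \label{lemma:potentials}
 The following properties hold.
 \begin{enumerate}[label=(\roman*)]
  \item The norms of~$f$ in~$L^9(B_3)$, and of~$\nabla f$ and~$\nabla\Phi$
  in~$L^{3/2}(B_3)$, are at most~$C$.
  \item If~$|y|\leq\eps\leq1/2$, then
  $\displaystyle\int_{B_2}\left(|D_yf|^2+|D_y\Phi|^2\right)\leq C\eps^2\log(1/\eps)$.
  \item There exists a $1$-form~$a_0$ with~$\|a_0\|_{C^2(B_3)}\leq C$ such that
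  $a:=\d^*\Phi+a_0$ satisfies~$\d a=2\pi J$ in~$B_3$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Let~$\rho(x):=\dist(x,\spt\mu_*)$. The upper bound in~\eqref{density}, applied on dyadic
 annuli, gives
 \[
  f\leq C\log(8/\rho),\qquad|\nabla f|+|\nabla\Phi|\leq C/\rho\qquad\textrm{in }B_3.
 \]
 By the lower bound and a covering argument, the set~$B_3\cap\{\rho<r\}$ has Lebesgue
 measure at most~$Cr^2$, for any~$r>0$. This proves~(i).

 Let~$x\in B_2$. If~$\rho(x)\geq2\eps$, then $|D_yf(x)|+|D_y\Phi(x)|\leq C\eps/\rho(x)$. The
 square of this bound has integral at most~$C\eps^2\log(1/\eps)$ over~$B_2\cap\{\rho\geq2\eps\}$.
 If~$\rho(x)<2\eps$, the part of~$\mu_*$ outside~$B_{4\eps}(x)$ contributes at most~$C$ to the
 differences. Estimating the two potentials of the remaining part separately, we find
 \[
  |D_yf(x)|+|D_y\Phi(x)|\leq C\log\frac{8\eps}{\rho(x)}+C\log\frac{8\eps}{\rho(x+y)}.
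 \]
 The square of this bound has integral at most~$C\eps^2$ over~$B_2\cap\{\rho<2\eps\}$.
 This proves~(ii).

 In~$B_4$ we have~$\d J_*=0$, so~$\d\Phi$ is harmonic there. Since
 $\|\nabla\Phi\|_{L^1(B_4)}\leq C$, all the derivatives of~$\d\Phi$ are bounded on~$B_3$. The
 form $\d^*\d\Phi=2\pi J-\d\d^*\Phi$ is closed in~$B_4$, and the Poincar\'e lemma provides
 a primitive~$a_0$ as in~(iii).
\end{proof}

The functions~$f$ and~$\Phi$ have infinite Dirichlet energy. We now truncate them in a
way that preserves the inequality between their sources. Let~$\ell\geq1$ be a regular value
of~$f$ on~$\R^d\setminus\spt\mu_*$; by Sard's lemma, we can let~$\ell\to+\infty$ along such
values. The set~$U_\ell:=\{f>\ell\}$ is open, smooth and bounded uniformly in~$\ell$, and it
contains~$\spt\mu_*$. Let~$f_\ell$, $\Phi_\ell$ be the continuous functions that agree
with~$f$, $\Phi$ outside~$U_\ell$ and are harmonic in~$U_\ell$. Thus, $f_\ell=\min\{f,\ell\}$.
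Both functions are Lipschitz and vanish at infinity, so
\[
 f_\ell=\Gamma*\mu_\ell,\qquad\Phi_\ell=\Gamma*J_\ell
\]
for some measures~$\mu_\ell$, $J_\ell$ with bounded densities on~$\partial U_\ell$. By the
divergence theorem, $\mu_\ell(\R^d)=\mu_*(\R^d)$. We set~$a_\ell:=\d^*\Phi_\ell+a_0$.

\begin{lemma} \label{lemma:truncation}
 We have~$|J_\ell|\leq\mu_\ell$ and~$|\Phi_\ell|\leq f_\ell\leq f$. As~$\ell\to+\infty$, we have
 $f_\ell\to f$ and~$\Phi_\ell\to\Phi$ in~$L^2(B_3)$, while $\mu_\ell\rightharpoonup\mu_*$
 and~$J_\ell\rightharpoonup J_*$ as measures. Moreover, the function
 $g_\ell:=|\nabla f-\nabla f_\ell|+|a-a_\ell|$ vanishes a.e.\ in~$B_3\setminus U_\ell$, and
 \begin{equation} \label{g-ell}
  \|g_\ell\|_{L^1(B_3)}\leq C\ell^{-2}.
 \end{equation}
\end{lemma}
\begin{proof}
 For any constant unit $2$-form~$e$, the function~$f-e\cdot\Phi$ is the potential of a
 non-negative measure, hence it is superharmonic. So is its harmonic replacement
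 $f_\ell-e\cdot\Phi_\ell$. This means that~$e\cdot J_\ell\leq\mu_\ell$ for all such~$e$,
 that is, $|J_\ell|\leq\mu_\ell$. The pointwise bounds follow. The convergence of the
 potentials follows by dominated convergence, and it implies that of the measures.
 Finally,
 \[
  \int|\nabla\Phi_\ell|^2=2\pi\int\Phi_\ell\cdot\d J_\ell\leq2\pi\ell\,\mu_*(\R^d),
 \]
 while~$|U_\ell\cap B_3|\leq C\ell^{-9}$ by Lemma~\ref{lemma:potentials}.(i). H\"older's inequality
 gives $\|g_\ell\|_{L^1(B_3)}\leq C\ell^{-3}(1+\ell^{1/2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

We fix~$\chi\in C^\infty_{\mathrm c}(B_2)$ such that~$0\leq\chi\leq1$ and~$\chi=1$
on~$\overline B_1$, and we set~$w:=\chi^2$. The symbol~$\fint\d y$ denotes the average
over~$y\in B_\eps$. The number~$\eps$ is fixed, and~$o(1)$ stands for a quantity that tends to
zero as~$\ell\to+\infty$.

\setcounter{step}{0}
\begin{step}[Comparison with a translate]
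 Let~$y\in B_\eps$ and set
 \[
  F:=D_yf_\ell,\qquad\psi:=\chi^2F.
 \]
 We apply Lemma~\ref{lemma:comparison} in~$B_{5/2}$, taking for~$T_1$ the translate of~$T$
 by~$-y$, for~$T_2$ the current~$T$ itself, and the $1$-form~$D_ya$. Since
 $-\Delta D_yf=2\pi(\mu_1-\mu_2)$ in this ball, we obtain
 \[
  \int\nabla\psi\cdot\nabla D_yf\leq\int|\nabla\psi|\,|D_ya|.
 \]
 Consequently,
 \begin{equation} \label{step1-1}
  \int\nabla\psi\cdot\nabla F-\int|\nabla\psi|\,|D_ya_\ell|
  \leq e_\ell(y):=\int_{B_2}|\nabla\psi|\,\big(g_\ell+g_\ell(\cdot+y)\big).
 \end{equation}
 The function~$f_\ell$ is constant on~$U_\ell$. Hence
 $|\nabla\psi|\leq C\ell+|\nabla f(\cdot+y)|$ on~$U_\ell$, and
 $|\nabla\psi|\leq C\ell+|\nabla f|$ on~$U_\ell-y$. By Fubini's theorem and~\eqref{g-ell},
 \[
  \fint e_\ell(y)\,\d y\leq C\left(\ell+\eps^{-d}\|\nabla f\|_{L^1(B_3)}\right)
  \|g_\ell\|_{L^1(B_3)}=o(1).
 \]
 Now write~$\nabla\psi=\chi G$, where~$G:=\chi\nabla F+2F\nabla\chi$. Pointwise, we have
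 \[
  \begin{split}
   2\nabla\psi\cdot\nabla F-2|\nabla\psi|\,|D_ya_\ell|
   &\geq2G\cdot\chi\nabla F-|G|^2-\chi^2|D_ya_\ell|^2\\
   &=\chi^2\left(|\nabla F|^2-|D_ya_\ell|^2\right)-4F^2|\nabla\chi|^2.
  \end{split}
 \]
 We insert this in~\eqref{step1-1} and average over~$y$. By
 Lemmas~\ref{lemma:potentials}.(ii) and~\ref{lemma:truncation},
 \begin{equation} \label{step1}
  \fint\!\int w\left(|\nabla D_yf_\ell|^2-|D_ya_\ell|^2\right)\d x\,\d y
  \leq C\eps^2\log\frac1\eps+o(1).
 \end{equation}
\end{step}

\begin{step}[Reduction to a double integral]
 Let~$\omega:=D_y\Phi_\ell$, so that~$D_ya_\ell=\d^*\omega+D_ya_0$. We have
 $\|D_ya_0\|_{C^1(B_2)}\leq C\eps$. Integrating the mixed term by parts and applying
 Lemma~\ref{lemma:Gaffney}, we find
 \[
  \int w\,|D_ya_\ell|^2\leq\int w\,|\nabla\omega|^2+C\int_{B_2}|\omega|^2+C\eps^2.
 \]
 Next, we integrate~$w|\nabla F|^2$ and~$w|\nabla\omega|^2$ by parts. The terms that
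 contain~$\Delta w$ are again controlled by Lemma~\ref{lemma:potentials}.(ii), so~\eqref{step1}
 gives
 \begin{equation} \label{step2-1}
  I_\ell:=\fint\left(\int wF\,\d(D_y\mu_\ell)-\int w\,\omega\cdot\d(D_yJ_\ell)\right)\d y
  \leq C\eps^2\log\frac1\eps+o(1).
 \end{equation}
 Consider the measure on~$\R^d\times\R^d$ given by
 \[
  \d\Pi_\ell(x,x'):=\d\mu_\ell(x)\,\d\mu_\ell(x')-\d J_\ell(x)\cdot\d J_\ell(x').
 \]
 It is symmetric, and it is \emph{non-negative} by Lemma~\ref{lemma:truncation}.
 With~$z:=x-x'$, the quantity in brackets in~\eqref{step2-1} equals
 \[
  \iint\Big\{w(x-y)\big(\Gamma(z)-\Gamma(z-y)\big)
  +w(x)\big(\Gamma(z)-\Gamma(z+y)\big)\Big\}\,\d\Pi_\ell.
 \]
 We change~$y$ into~$-y$ in the second term, and then we symmetrise under
 $(x,x',y)\mapsto(x',x,-y)$. The result is
 \begin{equation} \label{step2}
  I_\ell=\iint\!\fint W(x,x',y)\big(\Gamma(z)-\Gamma(z-y)\big)\,\d y\,\d\Pi_\ell,
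 \end{equation}
 where
 \[
  W(x,x',y):=\tfrac12\big(w(x)+w(x-y)+w(x')+w(x'+y)\big)\geq0.
 \]
 By Taylor's formula,
 \begin{equation} \label{W}
  \big|W(x,x',y)-w(x)-w(x')\big|
  \leq\tfrac12\big|y\cdot(\nabla w(x')-\nabla w(x))\big|+C\eps^2\leq C\eps(\eps+|z|).
 \end{equation}
\end{step}

\begin{step}[Positivity of the kernel]
 Let~$\bar\Gamma(z):=\fint\Gamma(z-y)\,\d y$. This function is continuous and bounded
 by~$C\eps^{-n}$. By Newton's theorem, $\Gamma-\bar\Gamma$ is positive in~$B_\eps$ and vanishes
 outside. By scaling, it is at least~$c\eps^{-n}$ in~$B_{\eps/2}$. We define
 $\tilde\Gamma:=\min\{\Gamma,\,\bar\Gamma+\eps^{-n}\}$ and
 \[
  \mathcal K(x,x'):=\fint W(x,x',y)\big(\tilde\Gamma(z)-\Gamma(z-y)\big)\,\d y.
 \]
 Since~$W$ and~$\Pi_\ell$ are non-negative, \eqref{step2} implies
 $\iint\mathcal K\,\d\Pi_\ell\leq I_\ell$. The kernel~$\mathcal K$ is bounded and continuous,
 so we can let~$\ell\to+\infty$ in~\eqref{step2-1}:
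 \begin{equation} \label{step3}
  \iint\mathcal K\,\d\Pi\leq C\eps^2\log\frac1\eps,\qquad
  \d\Pi:=\d\mu_*(x)\,\d\mu_*(x')-\d J_*(x)\cdot\d J_*(x').
 \end{equation}
 The average of~$|\tilde\Gamma(z)-\Gamma(z-y)|$ over~$y$ is at most~$C\eps(\eps+|z|)^{-n-1}$.
 Together with~\eqref{W}, this gives
 \[
  \mathcal K(x,x')\geq\big(w(x)+w(x')\big)(\tilde\Gamma-\bar\Gamma)(z)
  -C\eps^2(\eps+|z|)^{-n}\big(\mathbf 1_{B_3}(x)+\mathbf 1_{B_3}(x')\big).
 \]
 We have~$0\leq\Pi\leq2\mu_*\otimes\mu_*$. By~\eqref{density}, the last term therefore has
 integral at most~$C\eps^2\log(1/\eps)$ with respect to~$\Pi$. The first term is non-negative, and
 it is at least~$c\eps^{-n}$ when~$x\in\overline B_1$ and~$|z|<\eps/2$. Finally, on~$B_4\times B_4$,
 \[
  \d\Pi=\big(1-\tau(x)\cdot\tau(x')\big)\,\d\mu(x)\,\d\mu(x')
  =\tfrac12|\tau(x)-\tau(x')|^2\,\d\mu(x)\,\d\mu(x').
 \]
 Thus~\eqref{step3} proves~\eqref{main} with balls of radius~$\eps/2$ in place of~$\eps$.
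 This is equivalent to the statement. \qed
\end{step}

\section{Applications to the geometry of minimisers}
\label{sect:appl}

\subsection{The curvature estimate}

We first use Theorem~\ref{th:main} to discard a small set of points. At each remaining
point and each scale, we isolate a thin layer of~$T$ and consider the Hessian of its
mollified average. We show that this Hessian changes by a summable amount from one scale to
the next.

\begin{proof}[Proof of Theorem~\ref{th:curvature}]
 \setcounter{step}{0}
 Let~$\alpha:=1/(2n+2)$. We will choose a large integer~$N$ and then a small
 number~$t_0>0$, both depending only on~$d$, $\Omega$, $K$ and~$\Lambda$. Given~$\lambda\geq2$
 and an integer~$k\geq0$, let
 \[
  t_k:=2^{-k}t_0,\qquad r_k:=t_k/\lambda,\qquad\sigma_k:=2Nr_kt_k^\alpha.
 \]
 We take~$t_0$ so small that~$\sigma_k\leq r_k/2$, and that all the balls used below lie in a
 fixed compact subset of~$\Omega$.

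 \begin{step}[The exceptional set]
  For~$x\in K$, let
  \[
   E(x,r,\sigma):=r^{-n}\sigma^{-n}\int_{B_r(x)}\int_{B_\sigma(x')}
   |\tau(x')-\tau(x'')|^2\,\d\mu(x'')\,\d\mu(x').
  \]
  Fubini's theorem, \eqref{density} and Theorem~\ref{th:main}, applied to a larger compact
  set, give $\int_KE(x,r,\sigma)\,\d\mu(x)\leq C\sigma^2\log(1/\sigma)$. We call~$x\in K$
  \emph{good} if
  \begin{equation} \label{good}
   E(x,4r_k,8r_k)\leq t_k^{2-\alpha}\quad\textrm{and}\quad
   E(x,4r_k,3\sigma_k)\leq t_k^{2+\alpha}\qquad\textrm{for all }k\geq0.
  \end{equation}
  By Chebyshev's inequality, the set of points in~$K$ that are not good has $\mu$-measure at
  most
  \[
   C\sum_{k\geq0}\lambda^{-2}t_k^\alpha\left(\log\lambda+\log\frac1{t_k}\right)
   \leq C\lambda^{-2}\log\lambda.
  \]
  It is therefore enough to prove that~$|A(x)|\leq C\lambda$ at any good point~$x\in\Reg T$.
  The theorem then follows by renaming~$\lambda$, because it is trivial for
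  bounded~$\lambda$.

  We assume that this point is the origin. We write~$x=(z,\xi)\in\R^n\times\R^2$, with
  coordinates chosen so that~$\tau(0)=e_1\wedge\ldots\wedge e_n$. Let~$\bar\tau_k$ be the
  $\mu$-average of~$\tau$ on~$B_{4r_k}$. By~\eqref{density} and the first condition
  in~\eqref{good}, the average of~$|\tau-\bar\tau_k|^2$ on this ball is at
  most~$Ct_k^{2-\alpha}$. Hence $|\bar\tau_{k+1}-\bar\tau_k|\leq Ct_k^{1-\alpha/2}$. As
  $\bar\tau_k\to\tau(0)$, summation gives
  \begin{equation} \label{tilt}
   \int_{B_{4r_k}}|\tau-\tau(0)|^2\,\d\mu\leq Cr_k^nt_k^{2-\alpha},
  \end{equation}
  with a constant that is independent of~$N$ and~$t_0$.
 \end{step}

 \begin{step}[Isolating a layer]
  Fix~$k$, and write~$r:=r_k$, $t:=t_k$, $b:=rt^\alpha$. Let~$g\in C^\infty_{\mathrm c}(-1,1)$
  satisfy $0\leq g\leq1$ and~$g=1$ on~$[-1/2,1/2]$. Suppose that~$x_1=(z_1,\xi_1)\in\spt T$
  has $|z_1|\leq r$ and~$|\xi_1|=2ib$, for some~$i\in\{0,\ldots,N\}$. The function
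  $v_i(x):=g(|\xi|/b-2i)$ is smooth, equals~$1$ on~$B_{b/2}(x_1)$, and satisfies
  $|\nabla^Tv_i|\leq Cb^{-1}|\tau-\tau(0)|$. We apply~\eqref{monotonicity} between the
  radii~$b/2$ and~$r$, and we use~\eqref{density} and~\eqref{tilt}:
  \[
   \omega_n\leq r^{-n}\int_{B_r(x_1)}v_i\,\d\mu+C(r/b)^{n+1}t^{1-\alpha/2}.
  \]
  The last term equals~$Ct^{(1-\alpha)/2}$. If~$t_0$ is small, it follows that
  \begin{equation} \label{slab}
   \int_{B_r(x_1)}v_i\,\d\mu\geq\tfrac12\omega_nr^n.
  \end{equation}
  The functions~$v_i$ have disjoint supports, and~$\mu(B_{3r})\leq Cr^n$. We choose~$N$ so
  large that~\eqref{slab} cannot hold for all~$i\in\{1,\ldots,N\}$. Then, there exists
  $s_k\in[2b,\sigma_k]$ such that~$\spt T$ does not meet~$\{|z|\leq r_k,\ |\xi|=s_k\}$.

  The current~$T\mres\{|z|<r_k,\ |\xi|<s_k\}$ is thus stationary, and has no boundary, in the
  cylinder~$\{|z|<r_k\}$. We denote its mass measure by~$\mu^k$. Let~$\tau^0:=\tau\cdot\tau(0)$.
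  By the constancy theorem, there exists~$q_k\in\Z$ such that
  \begin{equation} \label{constancy}
   \int\varphi(z)\,\tau^0\,\d\mu^k=q_k\int\varphi\,\d z
   \qquad\textrm{for any }\varphi\in C_{\mathrm c}(B^n_{r_k}).
  \end{equation}
  By~\eqref{slab} with~$x_1=0$, the mass of~$\mu^k$ is at least~$\omega_nr^n/2$. Since
  $1-\tau^0=|\tau-\tau(0)|^2/2$, the estimate~\eqref{tilt} shows that~$q_k\geq1$, if~$t_0$ is small.
  This completes the choice of~$N$ and~$t_0$.
 \end{step}

 \begin{step}[The average of a layer is almost harmonic]
  We define an $\R^2$-valued distribution~$h_k$ on~$B^n_{r_k}$ by
  \[
   \langle h_k,\varphi\rangle:=\frac1{q_k}\int\varphi(z)\,\xi\,\tau^0\,\d\mu^k.
  \]
  For~$1\leq i\leq n$ and~$\gamma\in\{1,2\}$, let~$\tau_i^\gamma$ be the value on~$\tau$ of the
  form obtained from $\d z^1\wedge\ldots\wedge\d z^n$ by replacing~$\d z^i$ with~$\d\xi^\gamma$.
  We write~$\tau_i:=(\tau_i^1,\tau_i^2)$. Because the layer has no boundary,
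  \begin{equation} \label{Dh}
   \langle\partial_ih_k,\varphi\rangle=\frac1{q_k}\int\varphi(z)\,\tau_i\,\d\mu^k.
  \end{equation}
  On the graph of a linear map~$L\colon\R^n\to\R^2$, both~$\tau_i^\gamma$ and the
  entry~$P_{i,n+\gamma}$ of the projection equal~$L_i^\gamma+O(|L|^2)$. Therefore,
  $|\tau_i^\gamma-P_{i,n+\gamma}|\leq C|\tau-\tau(0)|^2$. By stationarity,
  $\int\partial_i\varphi\,P_{i,n+\gamma}\,\d\mu^k=0$. Hence~\eqref{tilt} and~\eqref{Dh} give
  \begin{equation} \label{harmonic}
   |\langle\Delta h_k,\varphi\rangle|\leq C\|\nabla\varphi\|_{L^\infty}\,r_k^nt_k^{2-\alpha}
   \qquad\textrm{for any }\varphi\in C^\infty_{\mathrm c}(B^n_{r_k}).
  \end{equation}
  Let~$\varrho\geq0$ be a radial mollifier on~$\R^n$, supported in~$B^n_{1/4}$. Let
  $\varrho_r:=r^{-n}\varrho(\cdot/r)$ and
  \[
   H_k:=\nabla^2(h_k*\varrho_{r_k})(0).
  \]
  The function~$\varrho-\varrho_{1/2}$ is radial and has zero integral, so it
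  equals~$\Delta\zeta$ for some~$\zeta\in C^\infty_{\mathrm c}(B^n_{1/4})$.
  We apply~\eqref{harmonic} to the second derivatives of~$r_k^{2-n}\zeta(\cdot/r_k)$ and obtain
  \begin{equation} \label{H1}
   \big|H_k-\nabla^2(h_k*\varrho_{r_{k+1}})(0)\big|\leq Cr_k^{-1}t_k^{2-\alpha}
   =C\lambda t_k^{1-\alpha}.
  \end{equation}
 \end{step}

 \begin{step}[Passing from one layer to the next]
  Write~$r:=r_k$, $t:=t_k$ and~$\sigma:=\sigma_k$. Let~$\varphi$ be a first derivative
  of~$\varrho_{r_{k+1}}$. It is supported in~$B^n_{r/8}$, and
  $|\varphi|+r|\nabla\varphi|\leq Cr^{-n-1}$. Since~$\sigma\leq r/2$, we can
  apply~\eqref{constancy} to the functions~$\varrho_\sigma(z-\cdot)$, $z\in\spt\varphi$, for either
  layer. Together with~\eqref{Dh}, this gives
  \[
   q_kq_{k+1}\langle\partial_ih_k-\partial_ih_{k+1},\varphi\rangle
   =\iint\varrho_\sigma(z'-z'')\,Q(x',x'')\,\d\mu^k(x')\,\d\mu^{k+1}(x''),
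  \]
  where
  \[
   Q(x',x''):=\varphi(z')\,\tau_i(x')\,\tau^0(x'')-\varphi(z'')\,\tau_i(x'')\,\tau^0(x').
  \]
  Both layers lie in~$\{|\xi|<\sigma\}$. So only pairs with~$|x'-x''|<3\sigma$ contribute, and for
  these pairs
  \[
   |Q(x',x'')|\leq Cr^{-n-1}\left(|\tau(x')-\tau(x'')|+\frac\sigma r\,|\tau(x')-\tau(0)|\right).
  \]
  We use the bound~$\varrho_\sigma\leq C\sigma^{-n}$, the Cauchy-Schwarz inequality,
  \eqref{density}, \eqref{tilt} and the second condition in~\eqref{good}:
  \[
   |\langle\partial_ih_k-\partial_ih_{k+1},\varphi\rangle|
   \leq\frac Cr\left(E(0,4r,3\sigma)^{1/2}+\frac\sigma r\,t^{1-\alpha/2}\right)
   \leq\frac Cr\,t^{1+\alpha/2}=C\lambda t^{\alpha/2}.
  \]
  Combined with~\eqref{H1}, this shows that $|H_{k+1}-H_k|\leq C\lambda t_k^{\alpha/2}$.
  Moreover, $|H_0|\leq C/r_0\leq C\lambda$ by~\eqref{Dh}. Hence~$|H_k|\leq C\lambda$ for all~$k$.

  Near the origin, $T$ is a constant multiple of the graph of a smooth map~$u$,
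  with~$u(0)=0$ and~$\nabla u(0)=0$. For large~$k$ we have
  $|u|\leq r_kt_k^\alpha<s_k$ on~$B^n_{r_k}$, because~$u$ vanishes to second order
  and~$\alpha<1$. Then~$h_k=u$, so~$H_k\to\nabla^2u(0)$ and
  $|A(0)|=|\nabla^2u(0)|\leq C\lambda$. \qedhere
 \end{step}
\end{proof}

\subsection{The dimension of the singular set}

\begin{proof}[Proof of Theorem~\ref{th:Almgren}]
 \setcounter{step}{0}
 Let~$K\subseteq\Omega$ be compact. Let~$\kappa\in C^\infty_{\mathrm c}(\R^d)$ be a radial function that
 vanishes outside~$B_1$ and is strictly decreasing in~$|x|$ on~$B_1$. We normalise it so that
 it has integral~$1$ over any $n$-plane through the origin. For large integers~$j$ and~$x$
 near~$K$, let
 \[
  \theta_j(x):=2^{jn}\int\kappa\big(2^j(x-x')\big)\,\d\mu(x'),\qquad
  g_j(x):=2^{j(n+1)}\int_{B_{2^{1-j}}(x)}|\tau(x)-\tau(x')|\,\d\mu(x').
 \]
 The function~$\theta_j$ is smooth, and it is an average of density ratios.
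 By~\eqref{monotonicity}, it decreases to~$\Theta$ as~$j\to+\infty$. By~\eqref{stationary},
 \[
  \nabla^T\theta_j(x)=2^{j(n+1)}\int\big(P(x)-P(x')\big)(\nabla\kappa)\big(2^j(x-x')\big)\,\d\mu(x').
 \]
 This identity, \eqref{density}, the Cauchy-Schwarz inequality and Theorem~\ref{th:main} give
 \begin{equation} \label{gj}
  |\nabla^T\theta_j|\leq Cg_j\leq C2^j,\qquad\int_Kg_j^2\,\d\mu\leq Cj.
 \end{equation}

 \begin{step}[A dichotomy]
  We claim that there exists~$\eta>0$ with the following property. For all large~$j$ and
  $\mu$-a.e.~$x\in K$ such that~$\dist(\theta_j(x),\Z)\geq\delta_0/3$, one has
  \begin{equation} \label{dichotomy}
   \textrm{either}\qquad\theta_{j-1}(x)-\theta_j(x)\geq\eta\qquad
   \textrm{or}\qquad g_j(x)\geq\eta\,2^j.
  \end{equation}
  Suppose not. We translate the offending points to the origin, dilate by~$2^j$ and pass to
  the limit. We obtain a minimising current in~$B_3$ whose orientation is constant in~$B_2$.
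  Having no boundary, this current is a sum of parallel planes in~$B_2$, with positive integer
  multiplicities. It also satisfies $\theta_{-1}(0)=\theta_0(0)\notin\Z$. A plane through
  the origin contributes the same integer to both quantities, while any other plane that
  meets~$B_2$ contributes strictly more to~$\theta_{-1}(0)$. Hence there are no other planes
  and~$\theta_0(0)\in\Z$, which is a contradiction.
 \end{step}

 \begin{step}[Cut-off functions of small energy]
  Fix an integer~$q\geq1$ and a smooth function~$\beta\colon\R\to[0,1]$, equal to~$0$
  on~$(-\infty,q+\delta_0/3]$ and to~$1$ on~$[q+2\delta_0/3,+\infty)$. For a large integer~$m$,
  choose~$m'$ such that $L_m:=\sum_{j=m}^{m'}1/j\geq m$, and let
  \[
   v_m:=\frac1{L_m}\sum_{j=m}^{m'}\frac{\beta(\theta_j)}j.
  \]
  Then~$v_m\to\beta(\Theta)$ pointwise, and~$\beta(\Theta)=\mathbf 1_{\{\Theta>q\}}$ $\mu$-a.e.

  At $\mu$-a.e.~$x\in K$, each index~$j$ with~$\beta'(\theta_j(x))\neq0$ satisfies~\eqref{dichotomy}.
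  The first alternative holds for at most~$C/\eta$ indices, because~$\theta_j(x)$ is monotone
  and bounded. Among the indices that satisfy the second alternative, let~$j_*$ be the largest.
  By~\eqref{gj}, the sum of~$g_j(x)/j$ over these indices is at most
  $C2^{j_*}/j_*\leq C\eta^{-1}g_{j_*}(x)/j_*$. In conclusion,
  $|\nabla^Tv_m|^2\leq CL_m^{-2}\sum_{j=m}^{m'}g_j^2/j^2$, and~\eqref{gj} yields
  \begin{equation} \label{capacity}
   \int_K|\nabla^Tv_m|^2\,\d\mu\leq\frac C{L_m}\to0\qquad\textrm{as }m\to+\infty.
  \end{equation}
 \end{step}

 \begin{step}[Reduction to multiplicity one]
  In the interior of~$K$, the boundary of~$T\mres v_m$ has mass at
  most~$\int_K|\nabla^Tv_m|\,\d\mu$. Letting~$m\to+\infty$, we see that~$T\mres\{\Theta>q\}$ has no
  boundary, for any~$q$. As~$\Theta$ is locally bounded, the multiplicity-one current
  $T':=T\mres\Theta^{-1}$ has no boundary either. It is minimising,
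  because~$\M(T)=\M(T')+\M(T-T')$, and it has the same support as~$T$. We can therefore
  assume that~$\Theta=1$ $\mu$-a.e.
 \end{step}

 \begin{step}[Conclusion]
  Take~$q=1$. Then~$v_m\to0$ in~$L^1(\mu\mres K)$. On the other hand, $v_m=1$ on~$K\cap\Sing T$,
  because~$\theta_j\geq\Theta\geq1+\delta_0$ there. Fix~$\gamma>0$, a radius~$r>0$, and a compact
  set~$K_0$ whose $r$-neighbourhood lies in~$K$. For~$x\in K_0\cap\Sing T$ and large~$m$,
  letting~$s\to0$ in~\eqref{monotonicity} gives
  \[
   \frac{\omega_n}2\leq\int_0^r\rho^{-n}\int_{B_\rho(x)}|\nabla^Tv_m|\,\d\mu\,\d\rho
   \leq C\int_0^r\left(\rho^{-n}\int_{B_\rho(x)}|\nabla^Tv_m|^2\,\d\mu\right)^{1/2}\d\rho.
  \]
  Hence, there exists~$\rho\in(0,r)$ such that
  $\int_{B_\rho(x)}|\nabla^Tv_m|^2\,\d\mu\geq c(\gamma,r)\,\rho^{n-2+\gamma}$. By Vitali's covering
  lemma, the $(n-2+\gamma)$-dimensional Hausdorff content of~$K_0\cap\Sing T$ is at most
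  $C(\gamma,r)\int_K|\nabla^Tv_m|^2\,\d\mu$. It vanishes by~\eqref{capacity}. \qedhere
 \end{step}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Lp}]
 The $L^p$-bound follows by integrating the estimate of Theorem~\ref{th:curvature}
 against~$p\lambda^{p-1}\d\lambda$. Hutchinson's integration by parts formula holds
 on~$\Reg T$, where the multiplicity is locally constant. Since $\H^{n-1}(\Sing T)=0$,
 the bound~\eqref{density} provides, on any compact set~$K$, Lipschitz
 functions~$0\leq\zeta_i\leq1$ that vanish near~$\Sing T$, tend to~$1$ $\mu$-a.e., and satisfy
 $\int_K|\nabla^T\zeta_i|\,\d\mu\to0$. We multiply the test functions by~$\zeta_i$ and pass to the
 limit, using that~$A\in L^1_{\mathrm{loc}}(\mu)$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
 Suppose first that~$d=4$. Let~$T_N$ be the current carried in~$B_2$ by the smooth complex
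 curve
 \[
  \big\{(z,w)\in\CC^2\colon z^2=4^{-N}(w^N-4^{-N})\big\}.
 \]
 It is minimising, by Wirtinger's inequality. Its mass is the sum of the areas of its two
 coordinate projections, counted with multiplicity. On~$T_N$ we have~$|w|<2$
 and~$|z|^2\leq2^{1-N}$, so $\M(T_N)\leq8\pi+N2^{1-N}\pi\leq9\pi$.

 Let~$w_1,\ldots,w_N$ be the solutions of~$w^N=4^{-N}$, and let~$s:=4N\cdot16^{-N}$. In the
 coordinates~$z=sZ$, $w=w_i+sW$, the equation of the curve is
 \[
  Z^2=e^{i\vartheta}\,W\big(1+O(Ns|W|)\big),\qquad\vartheta=\vartheta(i,N)\in\R.
 \]
 For large~$N$, the rescaled curve is thus $C^2$-close to a parabola on~$B_1$. Hence there
 exists~$c>0$ such that each of the~$N$ disjoint balls~$B_s((0,w_i))\subseteq B_1$ contains a part
 of~$T_N$, of mass at least~$cs^2$, on which~$|A|>c/s$. Since~$\log(1/s)\leq N\log16$, the claim
 follows with~$\lambda_N:=c/s$. For~$d>4$, we take the product with~$\R^{d-4}$, which is again
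 calibrated.
\end{proof}

In these examples the left-hand side of~\eqref{main}, for~$K=\overline B_1$ and~$\eps=s$, is at
least~$cNs^{n+2}$. Therefore, Theorem~\ref{th:main} is sharp as well.

\end{document}
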